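\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\cM}{\mathcal M}
\newcommand{\cD}{\mathcal D}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\step}[2]{\par\smallskip\noindent(#1). \emph{#2.}}

\begin{document}

\title{Finitely many topological changes for nonlocal geometric flows including perimeter terms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study planar sets whose boundary moves by curvature plus a spatially constant forcing. The forcing may be a function of the perimeter, the area-preserving multiplier, or a given function of time. Such sets can merge and pinch off. We prove that these topological changes cannot accumulate while the forcing stays bounded. Every singularity is an extinction point, a collapsing annulus, or a contact or cusp of finite even order, and the flow restarts uniquely once the contacts have been reconnected. Hence every smooth bounded set has a piecewise smooth evolution, for all time or until extinction. For the area-preserving flow this evolution has finitely many singular times in total and converges exponentially to a union of equal discs. Furthermore, the planar level set flow with a nonnegative forcing is classical outside a locally finite set of times. No convexity, symmetry or genericity is assumed.
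\end{abstract}

{\small {\bf MSC codes}: 53E10, 35K55, 35B60, 35R37}

\section{Introduction}

In this paper, we follow a bounded open set $E(t)\subset\R^2$ through its changes of topology when its boundary $\Gamma(t)$ moves with the normal velocity
\begin{equation}\label{flow}
\mathcal V=(\kappa-\lambda)\cN .
\end{equation}
Here $\kappa$ is the curvature, $\cN$ is the inner unit normal, and $\lambda$ is constant in space. Writing $L$ for the perimeter and $\chi$ for the number of components minus the number of holes, we treat
\[
\lambda=\begin{cases}
f(L), &\text{flows including perimeter terms \cite{DM,JSZ,TW}},\\
2\pi\chi/L, &\text{the area-preserving curve shortening flow (AP-CSF) \cite{Gage}},\\
\lambda(t), &\text{flows with a prescribed, locally bounded forcing}.
\end{cases}
\]
For $\lambda=0$, disjoint simple curves stay disjoint and simple, and each shrinks to a round point \cite{GH,Grayson}. With a forcing this is false. Embedded curves can touch themselves under the AP-CSF \cite{MS}, and both coalescence and pinch-off are observed numerically for $f(L)=(2\pi-\beta)/L$ \cite{DM}.

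Two kinds of theory are available. Classical solutions exist globally under restrictions on the initial curve, such as convexity \cite{Gage} or a lower bound on the turning of its subarcs \cite{Dittberner}. For general data one uses weak solutions, namely level set flows \cite{Giga}, flat flows \cite{FJM,MSS} and varifold solutions \cite{Takasao}. These can be non-unique after a contact \cite{BP,GK}. Julin, Morini, Ponsiglione and Spadaro \cite{JMPS} proved that planar area-preserving flat flows converge exponentially to unions of discs, and Arya, Jeon and Julin \cite{AJJ} obtained regularity for large times. These results do not limit the number of topological changes on the way. Angenent's theory of continuation through singularities \cite{Ang91} concerns immersed curves, which pass through each other instead of merging.

The same gap affects numerical analysis. Jiang, Su and Zhang \cite{JSZ} proved error estimates for three parametric schemes with $\lambda=f(L)$, assuming a smooth solution of fixed topology. In practice such a scheme is continued past a collision by cutting the curves, reconnecting them and starting again. To our knowledge, it has not been shown that this procedure makes sense even for the exact flow; see \cite{Kim} for a related question in the crystalline setting. A reconnection creates two cusps and adds $2\pi$ to the total absolute curvature, while the length it removes may be arbitrarily small. Thus neither quantity prevents infinitely many reconnections in finite time.

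We prove that the procedure is well defined and that such an accumulation does not occur. Our main observation is that the end of a thin gap sweeps out area at rate about $\pi$, however thin the gap is. A gap that has an end nearby and survives for a further time $\sigma$ must therefore have a width at least of order $\sigma$ somewhere. The influence of that end on the rest of the gap is exponentially small in a negative power of $\sigma$. This leaves enough room for analytic unique continuation, even in the presence of infinitely many reconnections. Our results are the following.
\begin{itemize}
\item Firstly, singular times do not accumulate while $\lambda$ is bounded. At each of them there are finitely many extinction points, collapsing annuli, contacts and cusps, and the contacts and cusps have finite even order (Theorem \ref{structure}).

\item Secondly, the flow restarts uniquely from curves with such cusps, also when $\lambda$ depends on the perimeter (Theorem \ref{restart}). For $\lambda=f(L)$ or $\lambda=\lambda(t)$, every smooth bounded set therefore has exactly one piecewise smooth evolution in which all contacts are reconnected. It exists for all time or until extinction (Theorem \ref{global}).

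\item Thirdly, every smooth bounded set has a global piecewise smooth AP-CSF with finitely many singular times on $[0,\infty)$. The larger of the numbers of components and holes never increases, and the solution converges exponentially to equal discs (Theorem \ref{apcsf}).
\end{itemize}
As a byproduct, the closed level set flow of a smooth compact set with a continuous forcing $\lambda(t)\ge0$ is classical outside a locally finite set of times (Corollary \ref{levelset}).

Several ideas are borrowed. The blow-up analysis rests on Huisken's monotonicity formula \cite{Huisken}, and the treatment of multiple sheets is in the spirit of Ilmanen \cite{Ilmanen} and White \cite{White00}. The curvature estimate near a cusp adapts the isoperimetric comparison of Hamilton \cite{Hamilton} and Andrews and Bryan \cite{AB}. The scale $t^{1/3}$ after a contact was found by Gulliver and Koo \cite{GK}.

Section 2 fixes the notations and collects standard tools. Section 3 proves a regularity criterion that allows several sheets. Section 4 describes singular times, and Section 5 restarts the flow. The global results are derived in Section 6, and Section 7 contains some conclusions.

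\section{Notations}

Curves are oriented so that $E$ lies on their left. We write $s$ for arclength, $\cT$ for the unit tangent and $\theta$ for its angle. The manifold distance between two sets is the area of their symmetric difference. For $P=(p,t)$ we set $Q_r(P)=B_r(p)\times(t-r^2,t+r^2)$. The positive constants $c$ and $C$ may change between occurrences.

We allow $\lambda$ to be merely measurable, with $|\lambda|\le\Lambda$. Accordingly, a flow is called \emph{smooth} if all its spatial derivatives exist and are locally Lipschitz in time. Along normal trajectories,
\begin{equation}\label{evol}
\theta_t=\theta_{ss},\qquad \kappa_t=\kappa_{ss}+\kappa^2(\kappa-\lambda),\qquad (\mathrm ds)_t=-\kappa(\kappa-\lambda)\dd s .
\end{equation}
A graph $y=u(x,t)$ solves
\begin{equation}\label{graph}
u_t=(\arctan u_x)_x\pm\lambda\sqrt{1+u_x^2},
\end{equation}
with the plus sign if $E$ lies below it. At an interior maximum of a function $\psi(p,t)$ over $\Gamma(t)$, its derivative along the flow is at most
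\begin{equation}\label{barrier}
\psi_t-D^2\psi(\cT,\cT)+\Lambda|\nabla\psi| .
\end{equation}
In particular, a disc disjoint from $\Gamma$ stays disjoint from it if its radius decreases by $R'=-1/R-\Lambda$. We call this the \emph{disc barrier}.

\begin{definition}\label{cusp}
A boundary point is a \emph{cusp} if, in orthogonal coordinates centred there, the boundary is locally the union of two graphs $u^-\le u^+$ over $[0,r]$, where $u^\pm\in C^\infty[0,r]$, $u^\pm(0)=u^\pm_x(0)=0$ and
\[
u^+-u^-=ax^k+O(x^{k+1}),\qquad a>0,\quad k\ge2\ \text{even}.
\]
It is a \emph{contact} if the same holds over $[-r,r]$. The region between the graphs is the \emph{thin phase}. A contact can be traversed in two ways. It is \emph{kept} if we follow each graph, and \emph{reconnected} if we regard it as two cusps.
\end{definition}

\begin{definition}\label{solution}
A \emph{piecewise smooth solution} on $[0,T)$ is a family of bounded open sets $E(t)$, each the interior of its closure, which is continuous in the manifold distance and has the following properties for some times $0<T_1<T_2<\cdots$ that do not accumulate in $[0,T)$.
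\begin{enumerate}
\item[(a)] Away from the $T_j$, the boundary $\Gamma(t)$ is a finite union of disjoint simple closed curves moving smoothly by \eqref{flow}.
\item[(b)] As $t\downarrow T_j$, these curves converge in length and, after reparametrization, uniformly to nonconstant closed curves. Together the limit curves traverse $\partial E(T_j)$ exactly once, finitely many points excepted.
\item[(c)] There is a singular point at each time $T_j$.
\end{enumerate}
In (c), the \emph{track} $\cM$ is the closure of $\bigcup_{t\ne T_j}\Gamma(t)\times\{t\}$. A point of $\cM$ with $0<t<T$ is \emph{singular} unless, in a space-time neighbourhood of it, $\cM$ is the union of one or two smoothly moving arcs, called \emph{sheets}.
\end{definition}

The $T_j$ are allowed to accumulate at $T$. In Sections 2--4 we work under the following assumption, which is verified by induction on $j$ in Section 6.

\smallskip
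\textbf{(Assumption 2.1)} $E(t)$ is a piecewise smooth solution on $[0,T)$ with $T<\infty$ and $|\lambda|\le\Lambda$, and the following hold at each $T_j$.
\begin{enumerate}
\item[(A1)] The singular set consists of finitely many points and finitely many \emph{collapsed curves}. A collapsed curve is the common smooth limit of two boundary curves as $t\uparrow T_j$, and it has a neighbourhood that misses $\Gamma(t)$ shortly after $T_j$.
\item[(A2)] The length ratios $\mathcal H^1(\Gamma(t)\cap B_r(p))/r$ are bounded for $t$ near $T_j$.
\item[(A3)] Each singular point $P=(p,T_j)$ has $\Theta(P)>3/2$, and $\dist(p,\Gamma(t))/\sqrt{t-T_j}\to\infty$ as $t\downarrow T_j$.
\end{enumerate}
Here $\Theta$ is the Gaussian density,
\[
\Theta(P_0)=\lim_{t\uparrow t_0}\int_{\Gamma(t)}\Phi_{P_0}\dd s,\qquad
\Phi_{P_0}(p,t)=\frac{e^{-|p-p_0|^2/4(t_0-t)}}{\sqrt{4\pi(t_0-t)}} .
\]

Every point of $\cM$ at time $T_j$ is then a limit of earlier points, so barrier arguments pass through $T_j$. By (A1) and (A2), an integral $\int\Psi(p,\theta)\dd s$ is continuous across $T_j$ except for the loss of the collapsed curves. Between the $T_j$,
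\begin{equation}\label{firstvar}
\frac{\mathrm d}{\mathrm dt}\int\Psi\dd s=-\int(\kappa-\lambda)\big[(\Psi+\Psi_{\theta\theta})\kappa+\nabla\Psi_\theta\cdot\cT-\nabla\Psi\cdot\cN\big]\dd s .
\end{equation}
Let the \emph{dissipation} $\nu$ be the measure $\kappa^2\dd s\dd t$ plus twice the length measure of each collapsed curve at its time $T_j$. We set $\cD(P,r)=\nu(Q_r(P))/r$. For $\varphi=\varphi(p)$,
\begin{equation}\label{energy}
\Big[\int\varphi\dd s\Big]_{t_1}^{t_2}=-\int_{\R^2\times(t_1,t_2)}\varphi\dd\nu+\int_{t_1}^{t_2}\!\!\int\big(\lambda\kappa\varphi+(\kappa-\lambda)\nabla\varphi\cdot\cN\big)\dd s\dd t .
\end{equation}

\begin{lemma}\label{tools}
\begin{enumerate}
\item[(i)] We have
\begin{equation}\label{mono}
\frac{\mathrm d}{\mathrm dt}\int\Phi_{P_0}\dd s\le-\frac12\int\Big(\kappa+\frac{(p-p_0)\cdot\cN}{2(t_0-t)}\Big)^2\Phi_{P_0}\dd s+\frac{\Lambda^2}2\int\Phi_{P_0}\dd s .
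\end{equation}
Consequently $\Theta$ is upper semicontinuous, $\Theta\ge1$ on $\cM$, and the length ratios are bounded on $[0,T)$ by a constant $D$. If $\Lambda r\le1$, the dissipation in a disc of radius $r$ during a time $2r^2$ is at most $CDr$.
\item[(ii)] If $\Theta(p,T)=1$, the flow near $p$ is a single sheet, smooth up to time $T$. Also, suppose that a smooth immersed solution is initially a single smooth arc in some disc. Then it remains a single arc with bounded derivatives in a smaller disc for a definite time, as long as it exists. The time and the bounds depend only on the initial arc, the discs, the total length and $\Lambda$.
\item[(iii)] Let $u$ solve \eqref{graph} on $(-\delta,\delta)\times(t_0-\delta^2,t_0]$ with $|u_x|\le M$ and $\Lambda\delta\le1$. Then at $(0,t_0)$,
\[
\delta|u_x|+\delta^2|u_{xx}|\le C(\sup|u|+\Lambda\delta^2),\qquad |\partial_x^ju|\le C_j\delta^{1-j}\quad(j\ge1).
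\]
Moreover, $u(\cdot,t_0)-u(0,t_0)$ extends holomorphically to $|z|<c\delta$ with modulus at most $C\delta$. The constants depend only on $M$ and $j$.
\item[(iv)] Suppose that a portion of $\Gamma(t)$ without end points over $|x|<\rho+\delta$ lies within vertical distance $w$ of a graph of slope at most $\eta$, and that $\int\kappa^2\dd s\le M$ on it. If $\eta+w/\delta+wM$ is small, then over $|x|\le\rho$ it is a union of graphs. Their slopes tend to zero with this quantity.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) follows from Huisken's formula \cite{Huisken}, identity \eqref{energy} and Young's inequality; the jumps at the $T_j$ are nonpositive. Part (ii) is White's local regularity theorem \cite{White05}, in its interior form and at the initial time. Its blow-up proof is unaffected by a bounded forcing. By (A3) and semicontinuity, there are no singular points near a point of density one.

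The estimates in (iii) are the usual interior estimates \cite{LSU}. Only differentiation in $x$ is needed, and $u_x$ solves a homogeneous linear equation. For analyticity we use the parameter trick of \cite{EPS}. Scale to $\delta=1$. Let $\varphi$ vanish near the parabolic boundary of a smaller cylinder, with $\varphi(0,t_0)=1$. Then $u_z(x,t)=u(x+z\varphi(x,t),t)$ has fixed boundary values and solves an equation whose coefficients are holomorphic in $z$ and in the unknown. Its linearization at $z=0$ maps $W^{2,1}_4$, with zero boundary values, isomorphically onto $L^4$, with a uniformly bounded inverse. By the implicit function theorem, $z\mapsto u_z(0,t_0)=u(z,t_0)$ has the stated extension.

For (iv), suppose the tangent at some point makes an angle $\alpha$ with the $x$-axis. This angle stays above $\alpha/2$ along an arc of length $\min\{\alpha^2/4M,\delta\}$. Unless $\alpha$ is small, that arc leaves the tube.
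\end{proof}

\section{A regularity criterion}

Gaussian density cannot distinguish two nearby sheets from two sheets that are about to reconnect. The dissipation in a cylinder extending to both sides in time can.

\begin{theorem}\label{epsreg}
There are $\eps_*>0$ and $C$, depending only on $D$, with the following property. If $Q_r(P)\subset\R^2\times(0,T)$ and $\Lambda r+\cD(P,r)\le\eps_*$, then $Q_{r/4}(P)$ contains no singular point, and $|\kappa|\le C/r$ there.
\end{theorem}

We first identify the curves on which \eqref{mono} is almost an equality.

\begin{lemma}\label{shrinker}
Let $\Gamma_i$ be finite unions of disjoint simple closed curves with length ratios at most $D$, and let $\kappa+p\cdot\cN/2\to0$ locally in $L^2$. Then a subsequence converges locally in $C^1$, with $m\ge0$ sheets, to a line through the origin or to the circle of radius $\sqrt2$ about the origin.
\end{lemma}

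\begin{proof}
The lengths and $\int\kappa^2\dd s$ are locally bounded. So a subsequence converges in $C^1$ to a union of complete curves satisfying $\kappa=-p\cdot\cN/2$, with locally finite length and no transversal crossing. By \cite{AL}, such curves are lines through the origin, the circle, or closed curves with transversal self-crossings. Two distinct lines cross, and so do a line and the circle.
\end{proof}

\begin{proof}[Proof of Theorem \ref{epsreg}]
By scaling, it suffices to consider a sequence of flows with $\Lambda_i+\cD_i(0,1)\to0$, and to show that for large $i$ they have no singular points and uniformly bounded curvature in $Q_{1/4}$. The main point is
\begin{equation}\label{allscales}
\sup\{\cD_i(P,\rho):P\in Q_{1/2},\ \rho\le1/4\}\to0 .
\end{equation}
Suppose that this fails. Then for some $\eps_0>0$, which we may take as small as we wish, there are $P_i$ and $\rho_i\to0$ with $\cD_i(P_i,\rho_i)>\eps_0$ and $\cD_i(P_i,\rho)\le\eps_0$ for $2\rho_i\le\rho\le1/4$. Rescale by $\rho_i$ about $P_i$ and drop the index. Then $\Lambda=o(1)$ and
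\begin{equation}\label{stop}
\cD(0,1)>\eps_0,\qquad \cD(0,R)\le\eps_0\quad\text{for each fixed }R\ge2\text{ and large }i .
\end{equation}
Fix a small $\beta>0$, and then large numbers $K$ and $R_0$. Below, $C$ depends only on $D$.

\step{1}{The number of sheets is the same before and after}
The time integral of the squared term in \eqref{mono}, centred at $0$, is at most $C$. Hence it is as small as we like on some interval $(-2R^2,-R^2)$ with $R\ge R_0$ and $R$ bounded independently of $i$. Choose a time $t_-$ in this interval at which both this term and $\int_{B_{3R}}\kappa^2\dd s$ are at most three times their averages. For small $\eps_0$, \eqref{stop} excludes the circle in Lemma \ref{shrinker}. After a rotation, $\Gamma(t_-)\cap B_{KR}$ thus consists of $m$ graphs over the $x$-axis, of height at most $R/K$ and slope at most $1/K$.

Disc barriers of radius $KR/3$ now give
\begin{equation}\label{strip}
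\Gamma(t)\cap B_{3R}\subset\{|y|\le CR/K\},\qquad t_-\le t\le R^2 .
\end{equation}
Choose $t_+\in(R^2/2,R^2)$ with $\int_{B_{3R}}\kappa^2\dd s\le C\eps_0/R$. By Lemma \ref{tools}(iv), this part of $\Gamma(t_+)$ consists over $|x|\le2R$ of $m'$ graphs of slope less than $\beta/2$. By \eqref{energy} and \eqref{stop}, the length weighted by a cutoff for $B_{2R}$ changes by at most $C\sqrt{\eps_0}R+o(1)$ between $t_-$ and $t_+$. Therefore $m'=m$.

\step{2}{Dissipation at steep points}
Let $0\le\omega\le1$ be a smooth function on the space of lines. We take it equal to one on the lines that meet $B_2$ and make an angle at least $2\beta$ with the $x$-axis, and supported on those that meet $B_3$ and make an angle at least $\beta$. For large $K$ and $R_0$, the lines in its support meet the strip \eqref{strip} only inside $B_{R/2}$. By Crofton's formula,
\[
\mathcal C(t):=\int\#\big(\ell\cap\Gamma(t)\cap B_R\big)\,\omega(\ell)\dd\ell=\int_{\Gamma(t)\cap B_R}\Psi\dd s,\qquad
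\Psi(p,\theta)=\int_0^\pi\omega(\ell_{p,\gamma})|\sin(\theta-\gamma)|\dd\gamma,
\]
where $\ell_{p,\gamma}$ is the line through $p$ with angle $\gamma$. The function $\Psi$ vanishes on $\Gamma(t)$ near $\partial B_R$ and is bounded below on $B_2$. Differentiation gives $\Psi+\Psi_{\theta\theta}=2\omega(\ell_{p,\theta})$ and $\nabla\Psi_\theta\cdot\cT=\nabla\Psi\cdot\cN$. So \eqref{firstvar} yields
\[
\mathcal C'(t)\le-\int_{\Gamma(t)\cap B_R}\omega(\ell_{p,\theta})\kappa^2\dd s+\Lambda^2DR .
\]
Each line in the support of $\omega$ meets each graph of step (1) exactly once. Hence $\mathcal C(t_-)=\mathcal C(t_+)$. It follows that the points with tangent angle at least $2\beta$, and the collapsed curves, contribute only $o(1)$ to $\nu(Q_2)$.

\step{3}{Dissipation at the remaining points}
Choose a $\pi$-periodic $\zeta$ with $\zeta(\theta)=\theta^2$ for $|\theta|\le2\beta$, $0\le\zeta\le C\beta^2$, $|\zeta'|\le C\beta$ and $|\zeta''|\le C$. Apply \eqref{firstvar} to $\varphi(p)\zeta(\theta)$, where $\varphi$ is a cutoff between $B_1$ and $B_2$. Since $\nu(Q_2)\le2\eps_0$, we get
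\[
\int_{-1}^1\!\int\varphi(\zeta+\zeta'')\kappa^2\dd s\dd t\le C\beta+o(1).
\]
With step (2) this gives $\cD(0,1)\le C\beta+o(1)$, which contradicts \eqref{stop} for small $\beta$. This proves \eqref{allscales}.

\step{4}{Conclusion}
Let $P=(p,t)$ be singular and let $\rho$ be small. By (A3) and the bound on the length ratios, $\Gamma(t-\rho^2)$ has length at least $c\rho$ in $B_{C\rho}(p)$, while $\Gamma(t+\rho^2)$ misses $B_{2C\rho}(p)$. Then \eqref{energy} gives $\cD(P,2C\rho)\ge c$. So \eqref{allscales} excludes singular points from $Q_{1/2}$.

If the curvature were unbounded in $Q_{1/4}$, the usual point selection and rescaling would give flows with $|\kappa(0)|=1$ and $|\kappa|\le2$ in a backward unit cylinder. By Lemma \ref{tools}(iii) they would have $\cD(0,1)\ge c$, again contrary to \eqref{allscales}.
\end{proof}

\begin{corollary}\label{blowup}
Let $P_0=(p_0,t_0)\in\cM$ with $0<t_0\le T$. Let $P_i\to P_0$ with $t_i\le t_0$ and $\Theta(P_i)\ge\Theta(P_0)$, and let $r_i\to0$. Rescale the flow parabolically by $r_i$ about $P_i$. Then a subsequence converges on compact subsets of $\R^2\times(-\infty,0)$, smoothly with $m\ge1$ sheets and without singular points, to a static line through the origin or to the shrinking circle. Accordingly, $\Theta(P_0)=m$ or $\Theta(P_0)=m\sqrt{2\pi/e}$.
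\end{corollary}

\begin{proof}
The rescaled Gaussian integrals tend to $\Theta(P_0)$ at every negative time. By \eqref{mono}, Lemma \ref{shrinker} applies along a subsequence at almost every $t<0$. Disc barriers show that a limit line at one time contains all later limits, and that a limit circle excludes later lines. A diagonal argument along times tending to $-\infty$ gives one limit flow, whose multiplicity is determined by $\Theta(P_0)$.

Since $\int\kappa\nabla\varphi\cdot\cN\dd s=-\int D^2\varphi(\cT,\cT)\dd s$, convergence in $C^1$ at almost every time suffices to pass to the limit in \eqref{energy}. Thus the dissipations converge to $m$ times the dissipation of the smooth limit. Theorem \ref{epsreg} now applies on small cylinders.
\end{proof}

For $P_i=P_0$ the type of the limit does not depend on the sequence, because the set of limits is connected. We call $P_0$ \emph{flat} or \emph{round} accordingly. Note that $3/2<\sqrt{2\pi/e}<2$. So a point with $2\le\Theta<3$ is flat with $m=2$; we call it a \emph{double point}.

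\section{Structure of singular times}

\begin{theorem}\label{structure}
Under Assumption 2.1, there are only finitely many $T_j$ in $[0,T)$, and $E(t)$ converges in the manifold distance to a set $E(T)$. Each $(p,T)\in\cM$ is of one of the following types.
\begin{enumerate}
\item[(i)] The flow near $p$ is a single sheet, smooth up to time $T$.
\item[(ii)] Near $p$, $\Gamma(t)$ consists of closed curves that shrink to $p$.
\item[(iii)] The point lies on a smooth closed curve onto which an annulus collapses, with both boundary curves converging smoothly.
\item[(iv)] The point is a contact of $E(T)$, and both sheets are smooth up to time $T$.
\item[(v)] The point is a cusp of $E(T)$. For $t$ near $T$, $\Gamma(t)$ is locally a single arc with one vertical tangent.
\end{enumerate}
There are finitely many annuli and finitely many points of types (ii), (iv) and (v). In cases (ii)--(v), $\Theta>3/2$. If $\lambda\ge0$ near $T$, the thin phase in (iii)--(v) cannot be $E$. If $\lambda\le0$ near $T$, it cannot be the complement of $E$.
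\end{theorem}

Case (iii) occurs for concentric circles. Before proving the theorem, we establish four lemmas at a flat point $P_0=(0,T)$ with $m\ge2$.

\begin{lemma}\label{gap}
We have $m=2$. The region between the sheets is not $E$ if $\lambda\ge0$ near $T$, and it is not the complement if $\lambda\le0$ near $T$. Moreover, there is $r_0>0$ such that, for every double point $P_1=(p_1,t_1)$ near $P_0$ and every $r\le r_0$, the two sheets of $\Gamma(t_1-r^2)$ in $B_r(p_1)$ lie within distance $C\Lambda r^2$ of each other.
\end{lemma}

\begin{proof}
Fix $\vartheta\in(0,1/2)$, and first take $P_1=P_0$. By Corollary \ref{blowup}, for small $r$ the flow in $B_{4r}(p_1)\times[t_1-4r^2,t_1-\vartheta^2r^2]$ consists of $m$ ordered, almost flat graphs. Select two of them. Let $W(r)$ and $W_0(r)$ be the largest and the smallest distance from a point of the first in $B_r(p_1)$ to the second, at time $t_1-r^2$. Both are at most $r$.

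The difference $w\ge0$ of the graphs solves $w_t=(bw_x)_x+g$ with $1/2\le b\le1$ and $|g|\le4\Lambda$. The Harnack inequality \cite{Moser} gives
\[
W(r)\le C_0\big(W(\vartheta r)+\Lambda r^2\big),
\]
where $C_0$ does not depend on $\vartheta$. Choose $C_0\vartheta\le1/2$. Iterating this inequality for the bounded quantity $W(r)/r$ gives $W(r)\le2C_0\Lambda r^2$.

If the two sheets have the same orientation, $g$ is a bounded multiple of $w_x$. If they have opposite orientations and the forcing pushes them apart, then $g\ge0$. In either case $w$ is a nonnegative supersolution of a homogeneous equation. Hence $W_0(r)\le C_0W_0(\vartheta r)$, and the iteration gives $W_0=0$. This contradicts embeddedness. Since neighbouring sheets have opposite orientations, we obtain $m=2$ and the statement on signs.

Now that $\Theta(P_0)=2$, Corollary \ref{blowup} provides the two graphs uniformly for all double points $P_1$ near $P_0$. The bound on $W$ therefore holds for them as well.
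\end{proof}

\begin{lemma}\label{flat}
After a rotation, the points $(x,y,t)$ of $\cM$ in a fixed box about $P_0$ satisfy
\begin{equation}\label{height}
|y|\le C\big(|x|+\sqrt{T-t}\big)^{7/4}.
\end{equation}
\end{lemma}

\begin{proof}
Let $rH(r)$ be the least half-width of a strip, centred on a line through $0$, that contains the flow in $B_r\times[T-r^2,T]$. By Corollary \ref{blowup} and disc barriers, $H(r)\to0$. Fix a small $\vartheta$ and let $r$ be small. Put $h=H(r)+\Lambda r$ and $t_1=T-\vartheta^2r^2$, and take the best line as the $x$-axis. The constants below do not depend on $\vartheta$.

By Lemma \ref{tools}(iii), both sheets satisfy $|u_x|+r|u_{xx}|\le Ch$ on $|x|\le r/2$ at time $t_1$. Their difference is at most $Ch\vartheta^2r$ on $|x|\le\vartheta r/2$ by Lemma \ref{gap}, so its derivative at $0$ is at most $Ch\vartheta$. Let $\ell$ be the affine function tangent to the lower sheet at $x=0$. For large $C_1$ and any $C_2\ge0$, the functions
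\[
\psi=\pm(y-\ell(x))-\frac hr\big(C_1(x^2+\vartheta^2r^2)+C_2(t-t_1)\big)
\]
are nonpositive on the flow over $|x|\le r/2$ at $t=t_1$, and over $|x|=r/2$ for $t\ge t_1$. By \eqref{barrier}, they stay nonpositive up to $T$ if $C_2$ is large.

Thus $|y-\ell(x)|\le Ch\vartheta^2r$ on the flow in $B_{\vartheta r}\times[t_1,T]$, which contains $P_0$. Hence $H(\vartheta r)\le C\vartheta(H(r)+\Lambda r)$. For small $\vartheta$ this gives $H(r)\le Cr^{3/4}$, and the best lines converge at the same rate.
\end{proof}

From now on we consider only the flow in this box. For $0<\sigma\le\rho^2$, we say that $\Gr(\rho,\sigma)$ holds if, for $T-\rho^2\le t\le T-\sigma$, the flow over $|x|\le\rho$ has no singular point and consists of two graphs $u^-\le u^+$ of slope at most $1/2$. The next lemma is the quantitative form of our main observation.

\begin{lemma}\label{persist}
There is $\eta>0$ such that the following holds for small $\rho$ and $0<\sigma\le\rho^2$. Suppose that, for $T-2\sigma\le t\le T-\sigma/2$, the flow over $|x|\le\rho+\sqrt\sigma$ lies within vertical distance $\eta\sigma/\rho$ of a fixed graph of slope at most $\eta$. Then, at time $T-\sigma$, the flow over $|x|\le\rho$ has no singular point and consists of two graphs of slope at most $1/2$.
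\end{lemma}

\begin{proof}
Take a sequence with $\eta,\rho\to0$ for which the conclusion fails over some $x_1\in[-\rho,\rho]$. By Lemma \ref{tools}(i), the dissipation in the region is at most $C\rho$. Hence $\int\kappa^2\dd s\le C\rho/(\sigma\sqrt\eta)$ outside a fraction $\sqrt\eta$ of the times. At the remaining times Lemma \ref{tools}(iv) applies, with $wM\le C\sqrt\eta$ and $w/\sqrt\sigma\le\eta$. So the curve is a union of graphs of slope $o(1)$ over the whole interval $|x|\le\rho+\sqrt\sigma/2$. There are exactly two, because there are two over $x=0$.

Rescale by $\sqrt\sigma$ about the point of the fixed graph over $x_1$. Along a subsequence, the flows converge in $C^1$ to a double line in $B_{1/2}$ at almost every time. As in Corollary \ref{blowup}, the dissipation tends to zero, and Theorem \ref{epsreg} gives smooth convergence with two sheets. This is a contradiction.
\end{proof}

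Taking the $x$-axis as the fixed graph and using \eqref{height}, we obtain
\begin{equation}\label{first}
\Gr(\rho,\rho^{5/2})\quad\text{holds for all small }\rho .
\end{equation}

Suppose that $\Gr(\rho,\sigma)$ holds with $\sigma\le\rho^{5/2}$. Extend $u^\pm(\cdot,T-\sigma)$ by constants to $\R$, and let each evolve by its own equation \eqref{graph} up to time $T$. Joining these solutions to $u^\pm$ gives solutions $v^\pm$ on $(-\rho,\rho)\times[T-\rho^2,T]$, with $|v^\pm_x|\le1/2$ and $|v^\pm|\le C\rho^{7/4}$. We call them the \emph{continuation} for $(\rho,\sigma)$, and we call $(v^+-v^-)(\cdot,T)$ its \emph{final gap}. The functions $v^\pm$ ignore all later reconnections and may cross.

\begin{lemma}\label{compare}
Let $\rho$ be small and $\sqrt\sigma\le\delta<\rho$, and put $e=\exp(-\delta/(2\sqrt\sigma))$. Then the flow satisfies $v^--e\le y\le v^++e$ over $|x|\le\rho-\delta$ up to time $T$. Similarly, let a graph solution of modulus at most $\rho$, defined over a subinterval of $(-\rho,\rho)$, agree with $v^+$ or $v^-$ until time $T-\sigma$. Then it differs from that function by at most $e$ at distance at least $\delta$ from the ends.
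\end{lemma}

\begin{proof}
Put $\rho'=\rho-\delta/2$. For $|x|\le\rho'$ and $t\ge T-\sigma$ we have $|v^\pm_{xx}|\le C/\delta$. For a large constant $C_1$, the function
\[
q=2\rho\,\exp\big(C_1(t-T+\sigma)/\sigma\big)\,\frac{\cosh(x/\sqrt\sigma)}{\cosh(\rho'/\sqrt\sigma)}
\]
satisfies $q_t>q_{xx}+(|v^+_{xx}|+\Lambda)|q_x|$. Hence $v^++q$ and its vertical translates are strict supersolutions of the equation for $v^+$. The flow lies below $v^++q$ at time $T-\sigma$ and over $|x|=\rho'$.

The region above the flow always belongs to the same phase. So at a maximum of $y-v^+-q$ the curve has the orientation of $v^+$, and the maximum principle applies. Finally, $q\le e$ on $|x|\le\rho-\delta$ for small $\rho$. The other inequalities are proved in the same way.
\end{proof}

\begin{proof}[Proof of Theorem \ref{structure}]
In steps (1)--(3), $P_0=(0,T)$ is a double point.

\step{1}{A lower bound for the gap}
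Fix a small $r$, and set
\[
\rho_n=(1+2^{-n})r,\qquad \delta_n=\rho_n-\rho_{n+1},\qquad \sigma_0=\rho_0^{5/2},\qquad \sigma_{n+1}=\sigma_n^2 .
\]
Let $I_n=\{|x|\le\rho_n-\delta_n/2\}$. The constants in this step do not depend on $r$ or $n$. By \eqref{first}, $\Gr(\rho_0,\sigma_0)$ holds. Suppose that $\Gr(\rho_l,\sigma_l)$ holds for all $l\le n$, and denote the continuations by $v_l^\pm$ and their final gaps by $g_l$.

We have $\delta_l/\sqrt{\sigma_l}\ge\sigma_l^{-1/20}$. By Lemma \ref{compare} and interpolation with Lemma \ref{tools}(iii), the difference $v^\pm_{l+1}-v^\pm_l$ and its first two $x$-derivatives are at most $\sigma_{l+1}$ on $I_{l+1}$. Summing over $l<n$ and using $|v_0^\pm|\le Cr^{7/4}$, we find
\begin{equation}\label{tele}
|\partial_xv_n^\pm|\le Cr^{3/4},\qquad |\partial_tv_n^\pm|\le Cr^{-1/4}\qquad\text{on }I_n\times[T-r^2/2,T].
\end{equation}

Assume in addition that
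\begin{equation}\label{tiny}
|g_n|\le\sigma_{n+1}\quad\text{on }I_n .
\end{equation}
Let $\sigma_{n+1}\le\sigma\le\sigma_n$. By Lemma \ref{compare} and \eqref{tele}, for $t\ge T-2\sigma$ the flow over $I_n$ lies within distance $Cr^{-1/4}\sigma\le\eta\sigma/\rho_{n+1}$ of the graph of $v_n^-(\cdot,T)$. Lemma \ref{persist} then gives $\Gr(\rho_{n+1},\sigma_{n+1})$. Thus there are two alternatives.
\begin{enumerate}
\item[(A)] Inequality \eqref{tiny} holds for every $n$. Then the flow over $|x|<r$ consists of two sheets that are smooth up to time $T$ and coincide at that time.
\item[(B)] For some $n$, $\Gr(\rho_n,\sigma_n)$ holds and $\max_{I_n}|g_n|>\sigma_n^2$.
\end{enumerate}

\step{2}{Finite order of vanishing in case (B)}
By Lemma \ref{tools}(iii), $g_n$ is holomorphic with $|g_n|\le1$ within distance $d=c\delta_n$ of $I_n$. Join a maximum point of $|g_n|$ on $I_n$ to $0$ by at most $C2^n$ discs of radius $d/4$, with consecutive centres at most $d/4$ apart. By the three circles theorem, the maximum of $|g_n|$ on each disc is at least the square of its maximum on the preceding one. Hence
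\[
\max_{|z|\le d/4}|g_n|\ge e^{-N},\qquad N=e^{C2^n}\log(1/\sigma_n)\le\sigma_n^{-1/100}.
\]
The last inequality holds for all $n$ once $r$ is small, because $\sigma_n=\sigma_0^{2^n}$. By Cauchy's estimates, the Taylor terms of order above $2N$ contribute at most $e^{-N}/2$ on this disc. So some Taylor coefficient of $g_n$ at $0$, of order at most $2N$, has modulus at least $e^{-N}/4$.

We show that this coefficient survives at all smaller scales. Put $r_i=2^{-i}\rho_n$ and $\tau_i=\min\{\sigma_n,r_i^{5/2}\}$. Then $\Gr(r_i,\tau_i)$ holds by (B) and \eqref{first}. Let $z_i^\pm$ be the continuations and $h_i$ their final gaps, so that $h_0=g_n$. Since $r_i\ge\tau_i^{2/5}$, Lemma \ref{compare} gives
\begin{equation}\label{dyadic}
|z^\pm_{i+1}-z^\pm_i|\le\exp(-c\tau_i^{-1/10})\qquad\text{on }|x|\le3r_{i+1}/4 .
\end{equation}
The function $h_{i+1}-h_i$ is holomorphic and bounded by $2$ on a disc of radius $cr_i$. By the two constants theorem and Cauchy's estimates, its coefficients of order at most $2N$ are bounded by
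\[
(C/r_i)^{2N}\exp(-c\tau_i^{-1/10})\le\exp(-c\tau_i^{-1/10}/2).
\]
Here we used $N\le\tau_i^{-1/100}$. Since $\tau_i\le\min\{\sigma_n,2^{-i}\}$, the sum over $i$ is at most $C\exp(-c\sigma_n^{-1/10}/4)$. The constants are still independent of $r$ and $n$, so this is less than $e^{-N}/8$ if $r$ was chosen small.

Now $r$ and $n$ are fixed. By \eqref{dyadic}, each Taylor coefficient of $h_i$ converges as $i\to\infty$, faster than any power of $r_i$. We have shown that not all limits vanish. Let $a$ be the first nonzero limit and $k$ its order. Also by \eqref{dyadic} and interpolation, each $x$-derivative of $z_i^\pm$ is bounded independently of $i$ for $|x|\le r_i/2$ and $t\ge T-r_i^2/2$. On this set, therefore,
\begin{equation}\label{expansion}
z_i^+-z_i^-=ax^k+O(r_i^{k+1})+O(T-t).
\end{equation}
Since $|z_i^\pm|\le Cr_i^{7/4}$, we have $k\ge2$.

\step{3}{Isolation of $P_0$ in case (B)}
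Given a small $\rho$, choose $i$ with $8\rho\le r_i<16\rho$. Let $\sigma\le\rho^2$. By \eqref{expansion} and Lemma \ref{compare}, for $t\ge T-2\sigma$ the flow over $|x|\le2\rho$ lies within distance $C(\rho^k+\sigma)$ of the graph of $z_i^-(\cdot,T)$. So Lemma \ref{persist} gives $\Gr(\rho,\rho^{k+1/2})$. The second part of Lemma \ref{compare} then yields
\begin{equation}\label{truegap}
(u^+-u^-)(x,T-\rho^{k+1/2})=ax^k+O(\rho^{k+1/2}),\qquad|x|\le\rho/2 .
\end{equation}
The left side is nonnegative, so $k$ is even and $a>0$.

Suppose that $P_1=(x_1,y_1,t_1)\ne P_0$ is a double point close to $P_0$, and that it is singular or has $t_1=T$. By \eqref{height} and \eqref{first}, $x_1\ne0$. Put $\rho=4|x_1|$. The graph property just proved, at radii at least $\rho$, shows that $t_1>T-\rho^{k+1/2}$. Apply Lemma \ref{gap} at $P_1$, at the time $T-\rho^{k+1/2}$. It shows that the gap near $x_1$ is at most $C\Lambda\rho^{k+1/2}$. This contradicts \eqref{truegap}. Hence no such point lies near $P_0$.

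\step{4}{Finiteness}
Let $(p,T)$ be round. For small $\rho$, $\Gamma(T-\rho^2)\cap B_{10\rho}(p)$ consists of $m$ smooth closed curves in $B_{2\rho}(p)$. Disc barriers keep the circle $\partial B_{6\rho}(p)$ free of the flow from then until $T$. Thus a fixed neighbourhood of $p$ contains only these curves and no earlier singular point. This is type (ii). Points of density one are of type (i) by Lemma \ref{tools}(ii). By Lemma \ref{gap}, all other points of $\cM$ at time $T$ are double points.

Near a double point, $\Theta<3$. In view of (A) and step (3), every point of $\cM$ at time $T$ therefore has a neighbourhood with no earlier singular point of density at least $2$. By compactness, all singular points at times close to $T$ are round. Each such $T_j$ strictly decreases the number of curves, so there are finitely many $T_j$.

In particular, there are finitely many round points at time $T$, and the double points at time $T$ form a compact set. Those in case (B) are isolated in it, and they cannot accumulate at a point in case (A). So they are finite in number. Those in case (A) form a compact smooth curve without boundary, which gives type (iii).

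\step{5}{The shape at time $T$ in case (B)}
We now know that the flow is smooth just before $T$. The function $\cos\theta$ solves $w_t=w_{ss}+\kappa^2w$. By Angenent's theorem \cite{Ang88}, for $t$ near $T$ its zeros are simple and constant in number. These vertical tangents move continuously, and they are local minima or maxima of $x$. Their abscissas satisfy $x'\ge-\Lambda$ at minima and $x'\le\Lambda$ at maxima, so they have limits as $t\uparrow T$.

Choose a small $r'$ such that no limit lies in $(0,r']$ and such that, at time $T$, the flow is smooth and transversal along $x=r'$. The latter is possible by Sard's theorem. A minimum with limit $0$ satisfies $x\le\Lambda(T-t)$, and by \eqref{first} there is no vertical tangent over $0\le x\le\Lambda(T-t)$. So for $t$ near $T$ there is no minimum over $[0,r']$. Every point over $[0,r']$ can then be followed along the curve, with $x$ decreasing, to one of the two points over $x=0$. Consequently, either the two sheets join at a single maximum whose abscissa tends to $0$, or they are graphs over all of $[0,r']$.

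In the second case their slopes are bounded, by the maximum principle for $\theta$. By Lemma \ref{compare} and interpolation, $u^\pm-z_i^\pm$ and all its $x$-derivatives are smaller than any power of $r_i$ on $[r_i/8,r_i/4]$. Hence $u^\pm(\cdot,T)\in C^\infty[0,r']$, and by \eqref{expansion} their difference is $ax^k+O(x^{k+1})$.

The same alternative holds for $x\le0$. If the graphs persist on both sides, on one side or on neither, we obtain type (iv), (v) or (ii), respectively. Finally, the slice of $\cM$ at time $T$ has zero area, so $E(t)$ converges in the manifold distance.
\end{proof}

\section{Restart from cusps}

Let $E$ be a bounded open set whose boundary is smooth apart from finitely many cusps and contacts. Keep or reconnect each contact, and let $\gamma$ be the resulting family of oriented closed curves.

\begin{theorem}\label{restart}
Let $\lambda$ be a given bounded function, or let $\lambda=f(L)$ with $f$ locally Lipschitz on $(0,\infty)$. Then \eqref{flow} has a smooth immersed solution on some interval $(0,t_0]$ that converges to $\gamma$ as $t\downarrow0$, uniformly, in length, and smoothly away from the cusps of $\gamma$. Its length ratios are bounded. Each cusp becomes a simple arc with one vertical tangent, contained in $\{x\ge ct^{1/3}\}$. Every smooth embedded solution that converges to $\gamma$ uniformly and in length coincides with this one.
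\end{theorem}

The proof uses a curvature bound $\eta/t$ with $\eta$ as small as we wish. We derive it by comparing the length of a chord with the area it cuts off.

Consider a simple arc in $\{x\le r\}$ that meets the line $x=r$ only at its ends, and let $F$ be the region between the arc and this line. A \emph{chord} is a segment in $\overline F$ that joins two points of the arc. We write $d$ for its length and $A$ for the area between it and the corresponding subarc. In the next lemma the normal points into $F$, so that the normal velocity is $\kappa-\mu$ with $\mu=\pm\lambda$.

For $R=R(t)=R_0+c_1Kt$ with $R_0>0$, put $\xi=d/R$ and define $G(d,t)$ by
\[
G(0,t)=0,\qquad \partial_dG=\begin{cases}\min\{R\xi^2/(1-\xi^2),\,1/K\},&\xi<1,\\ 1/K,&\xi\ge1 .\end{cases}
\]
It is convex in $d$. If $KR\le1$, then
\begin{equation}\label{Gbounds}
G\le\frac dK,\qquad G\ge\frac{d^3}{12R}\quad(d\le2R),\qquad G\ge\frac d{2K}\quad(d\ge2R).
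\end{equation}

\begin{lemma}\label{chord}
There are absolute constants $c_1$ and $C$ with the following property. Let $K\ge C(\Lambda+B)$. Suppose that such an arc moves smoothly on a time interval $[0,t_1]$ on which $KR\le1$, with length at most $1/K$ and $\kappa\ge-B$. Assume that $A\le G(d,t)$ holds for all chords at $t=0$, and at all times for chords starting at an end of the arc. Then it holds for all chords at all times, and $\kappa\le4/R$.
\end{lemma}

\begin{proof}
It suffices to prove $A<\widetilde G:=G+\eps'd$ for every $\eps'\in(0,1/K)$. The ratio $A/\widetilde G$ tends to zero with $d$, so it attains a positive maximum at each time.

\step{1}{A maximizing chord can be varied freely}
Suppose that a maximizing chord $pq$ contains a third point $o$ of the arc. If $o$ lies between $p$ and $q$ along the arc, then the lengths and areas of $po$ and $oq$ add up to those of $pq$. Since $\widetilde G$ is strictly superadditive, one of the two has a larger ratio. Otherwise one of the two is shorter and cuts off at least as much area. Both cases contradict maximality.

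Suppose next that the chord is tangent to the arc at $q$. Move $q$ along the arc so that it approaches $p$, and take the shortest chord on the new segment that contains its midpoint. Then $d$ decreases to first order in the displacement of the ends, while $A$ changes to higher order. This again increases the ratio.

Thus a maximizing chord that avoids the ends of the arc persists under small changes of $p$, $q$ and $t$. If the claim fails, $Z=\widetilde G-A$ therefore has a first zero at such a chord.

\step{2}{The differential inequality}
Let $\alpha_1,\alpha_2\in(0,\pi)$ be the interior angles between the chord and the subarc, and let $l$ be the length of the subarc. Extending the subarc at one end changes $d$ at rate $\cos\alpha_i$ and $A$ at rate $(d/2)\sin\alpha_i$. So $\alpha_1=\alpha_2=\alpha<\pi/2$, where $d\tan\alpha=2\partial_d\widetilde G$. Let primes denote extension at both ends with unit speed, and let $\kappa_1,\kappa_2$ be the curvatures at the ends. Then $d'=2\cos\alpha$ and
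\begin{align*}
d''&=-(\kappa_1+\kappa_2)\sin\alpha, & A''&=\sin2\alpha+\tfrac d2(\kappa_1+\kappa_2)\cos\alpha,\\
d_t&=-(\kappa_1+\kappa_2-2\mu)\sin\alpha, & A_t&=-2\alpha+\mu l+\tfrac d2(\kappa_1+\kappa_2-2\mu)\cos\alpha .
\end{align*}
Hence, at the first zero,
\begin{equation}\label{Zineq}
0\ge Z_t-Z''=G_t+S(\alpha)+\mu\Big(\frac d{\cos\alpha}-l\Big),\qquad S(\alpha)=2\alpha+\sin2\alpha-4G_{dd}\cos^2\alpha .
\end{equation}
Let $d_*$ be the value of $d$ at which the two entries in the minimum defining $\partial_dG$ agree. At $d=d_*$ we use the primitive of the first entry in \eqref{Zineq}, which touches $G$ from above.

\step{3}{Estimates of the three terms}
Let $d\le d_*$. Then $\alpha\ge\alpha_0:=2\arctan\xi\ge\xi$, and $G_d=(d/2)\tan\alpha_0$. Differentiating this identity gives $S(\alpha_0)=2(\alpha_0-\sin\alpha_0)$. Since $\mathrm dS/\mathrm d\alpha\ge4\cos^2\alpha$, we obtain $S(\alpha)\ge c_0\alpha^3$ with an absolute constant $c_0$. Moreover $G_d\le2\xi^2/K$, so
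\[
G_t=c_1K(2G-dG_d)/R\ge-2c_1\xi^3 .
\]
If $d>d_*$, then $\alpha\ge\pi/4$, $S(\alpha)\ge\pi/2$ and $G_t\ge-c_1$. In both cases $G_t+S\ge c\alpha^3$ if $c_1$ is small.

We claim that $|d/\cos\alpha-l|\le C\alpha^3/K$. For $\alpha\ge1/4$ this follows from $d/\cos\alpha\le d+2\partial_d\widetilde G\le5/K$. For $\alpha<1/4$ we have $d\le d_*$, and so $d\le\alpha/K$. Since $\kappa\ge-B$, the tangent along the subarc deviates from the chord by at most $\alpha+Bl$. This gives first $l\le2d$, and then $l-d\le Cd\alpha^2$, which proves the claim. For $K\ge C\Lambda$ we have contradicted \eqref{Zineq}.

Finally, short chords at a point with $\kappa>0$ have $A\sim\kappa d^3/12$, while $G\sim d^3/(3R)$. Hence $\kappa\le4/R$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{restart}]
In steps (1)--(4), $\lambda$ is given, and we treat each closed curve of $\gamma$ separately. We regard a neighbourhood of it as a flat annulus $U$ immersed in the plane, in which the parts that meet at a contact are separated. The curve is embedded in $U$.

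\step{1}{Smooth approximations}
At a cusp, write $u^\pm=g\pm bx^k$ with $g$ and $b>0$ smooth across $x=0$, and put $z=(y-g(x))/b(x)$. Fix a smooth $\Pi$ with $\Pi'>0$, $\Pi(\xi)=\xi$ for $\xi\le0$, and $\Pi(\xi)=\xi^{2k}$ for $\xi\ge1$. For small $\eps$ set
\[
\Xi_\eps=\pm\big(z^2-\eps\Pi(x/\delta)\big),\qquad\delta=\eps^{1/(2k)},
\]
with the plus sign if the thin phase is $E$. For $x\ge\delta$ this equals $\pm(z^2-x^{2k})$. Extend it along the rest of the curve as a defining function that is independent of $\eps$ and negative on the side of $E$. The curves $\gamma_{\eps,\beta}=\{\Xi_\eps=\beta\eps\}$, $|\beta|\le1$, are smooth and embedded in $U$. They foliate an annulus of area at most $C\sqrt\eps$ that contains the given curve in its interior.

Call the part of $\gamma_{\eps,\beta}$ near a cusp with $x\le r$ a \emph{pocket}. It is given by $y=g\pm bh$, where $h=\delta^k\sqrt q$ and $q$ equals $\Pi(x/\delta)$ plus a constant in $[-1,1]$. For $x\le2\delta$,
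\[
(bh)''\le C+\delta^{k-2}\big(Cq^{-1/2}-cq^{-3/2}\big)\le C,
\]
and for $x\ge2\delta$ we have $|(bh)''|\le C$. So there is $B$, independent of small $r$ and $\eps$, such that $\kappa\ge-B+2$ on the pockets, with the normal pointing into $F$, and $|\kappa|\le B-2$ over $r/2\le x\le2r$. We choose $K$ large, then $r\ll1/K$, then $t_0$, and finally $\eps$. We take $R_0=\eps$.

Every chord of a pocket satisfies $A\le Crd$. For ends on the same graph, this holds because $F$ has width at most $Cr^k$. For ends on different graphs with abscissas $x_1\le x_2$, the function $z$ has opposite signs at the ends, so $h(x_1)\le Cd$. Since $h$ is increasing, $A\le Crh(x_1)+Cr^kd\le Crd$.

Furthermore, $D^2\Xi_\eps$ is bounded and $|\nabla\Xi_\eps|\ge c\eps/\delta$ on the pocket. So a chord with $d\le2\eps$ spans a short subarc of curvature at most $C\delta/\eps$, and $A\le C\delta d^3/\eps$. By \eqref{Gbounds}, $A\le G(d,0)$ for all chords.

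\step{2}{Uniform estimates}
Let $\gamma_{\eps,\beta}(t)$ be the smooth evolutions. By Lemma \ref{tools}(ii), the two arcs near $x=r$ stay smoothly close to their initial positions up to a uniform time $t_0$. After decreasing $t_0$, the maximum principle for $\kappa$ shows that the curvature stays bounded outside the pockets, and that $\kappa\ge-B$ on them. By \cite{Ang88}, each pocket keeps exactly one vertical tangent. It stays in a disc of radius $Cr$ by \eqref{barrier}. Its length $l$ thus satisfies
\[
l\le Cr\Big(1+\int|\kappa|\dd s\Big)\le Cr(1+Bl).
\]
So $l\le Cr\le1/K$, and its total absolute curvature is bounded.

The area of $F$ decreases, so it is at most $Cr^{k+1}$. A chord starting at an end of the pocket either has $d\ge cr^k\ge2R$ and $A\le Crd$, or joins two nearby points of one graph and has $A\le Bd^3$. In both cases $A\le G$ by \eqref{Gbounds}. Hence Lemma \ref{chord} applies while the pocket is simple. Its conclusion $A\le d/K$ prevents the two graphs from touching, and it bounds the curvature. So $\gamma_{\eps,\beta}(t)$ exists and is embedded in $U$ up to $t_0$, and
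\begin{equation}\label{curv}
|\kappa|\le\frac4{R(t)}=\frac\eta{t+\tau},\qquad\eta=\frac4{c_1K},\quad\tau=\frac\eps{c_1K}.
\end{equation}
We take $K$ so large that $\Lambda\eta\le1/4$. These bounds are uniform over all $|\lambda|\le\Lambda$.

\step{3}{Stability}
Vary $\beta$, or vary the forcing in a direction $\dot\lambda$. The normal component $\psi$ of the variation of the curve solves $\psi_t=\psi_{ss}+\kappa^2\psi-\dot\lambda$. By \eqref{evol}, the terms containing $\kappa^2$ cancel in the evolution of $\|\psi\|_{L^1}$, and
\[
\frac{\mathrm d}{\mathrm dt}\|\psi\|_{L^1}\le\Lambda\max|\kappa|\,\|\psi\|_{L^1}+L|\dot\lambda| .
\]
With \eqref{curv}, Gronwall's inequality gives
\begin{equation}\label{stab}
\|\psi(t)\|_{L^1}\le(1+t/\tau)^{1/4}\|\psi(0)\|_{L^1}+2t\,(\sup L)\,\|\dot\lambda\|_{L^\infty(0,t)} .
\end{equation}
Integrating over $\beta$ with $\dot\lambda=0$ shows that the area between $\gamma_{\eps,-1}(t)$ and $\gamma_{\eps,1}(t)$ is $O(\eps^{1/4})$.

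\step{4}{Existence and uniqueness for a given forcing}
Along a subsequence, these two curves converge smoothly for $t>0$ to one solution, which is embedded in $U$ because $A\le d/K$. By Lemma \ref{tools}(ii) it attains the initial curve smoothly away from the cusps. For small $t$, the part of a pocket with $x\le\rho$ has length at most $C\rho$, as in step (2). This gives convergence uniformly and in length. The length ratios are bounded because the total absolute curvature is.

Consider any other solution that is embedded in $U$ and converges uniformly to the initial curve. For small $t$ it lies between $\gamma_{\eps,-1}(t)$ and $\gamma_{\eps,1}(t)$. It is simple and homotopic to them, so at a first touching point the orientations would agree. The strong maximum principle excludes this. Letting $\eps\to0$ proves uniqueness, and also convergence of the whole family.

To locate a pocket, note first that \eqref{barrier} gives $x\ge-\Lambda t$ and $|y|\le C(x^2+t)$ on it. Thus $|y|\le w:=C\rho^2$ for $x\le2\rho$ and $t\le\rho^2$. Apply \eqref{barrier} there to $y^2/w-x$. Its maximum is initially at most $w$. While it exceeds $-\rho$, it is attained in the interior and decreases at a rate at least $2/(5w)-3\Lambda$. So $x\ge\rho$ for $C\rho^3\le t\le\rho^2$, which gives $x\ge ct^{1/3}$.

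\step{5}{The nonlocal term}
Let $L_0$ be the length of $\gamma$, put $\Lambda=|f(L_0)|+1$, and let $L[\lambda](t)$ be the total length of the solution with forcing $\lambda$. For small $r$ and $t_0$ it stays as close to $L_0$ as we wish. So $\lambda\mapsto f(L[\lambda])$ preserves the ball of radius $\Lambda$ in $L^\infty(0,t_0)$.

The variation of the length is $-\int\kappa\psi\dd s$. Using \eqref{curv} and \eqref{stab} with $\psi(0)=0$, and letting $\eps\to0$, we obtain
\[
|L[\lambda_1](t)-L[\lambda_2](t)|\le4L_0\,\eta\,\|\lambda_1-\lambda_2\|_{L^\infty(0,t)} .
\]
For large $K$ the map is therefore a contraction, on $(0,t_0)$ and on every shorter initial interval. Its fixed point gives the solution. By step (4), the forcing of any other solution is a fixed point on a short initial interval, which proves uniqueness.
\end{proof}

\section{Global solutions}

In this section $E_0$ is any nonempty bounded open set with smooth boundary.

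\subsection{Flows including perimeter terms}

\begin{theorem}\label{global}
Let $\lambda\in L^\infty_{\rm loc}[0,\infty)$ be given, or let $\lambda=f(L)$, where $f$ is locally Lipschitz on $(0,\infty)$ and bounded on $[1,\infty)$. Then there is a unique maximal piecewise smooth solution on an interval $[0,T_*)$ that starts from $E_0$, is nonempty, and reconnects every contact. Either $T_*=\infty$, or the area of $E(t)$ tends to zero as $t\uparrow T_*$. There are finitely many singular times in each bounded subinterval of $[0,T_*)$ on which $\lambda$ is bounded, and each is described by Theorem \ref{structure}.
\end{theorem}

\begin{proof}
Suppose that the solution has been constructed on $[0,T)$ and satisfies Assumption 2.1. Then Theorem \ref{structure} applies at $T$. If $E(T)$ is empty, we stop. If all points are of type (i), the flow continues smoothly. Otherwise we discard the curves that have vanished or collapsed, reconnect all contacts, and apply Theorem \ref{restart}.

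The two pockets that come from a contact lie on opposite sides of it, so the new curves are embedded for a short time. Theorems \ref{structure} and \ref{restart} give (A1)--(A3) at $T$. They also show that no other continuation is possible. Assumption 2.1 passes to increasing unions of time intervals on which $\lambda$ has a common bound. Hence the construction can end at a finite time $T_*$ only if $E(T_*)$ is empty or $\lambda$ is unbounded near $T_*$.

In the latter case $\lambda=f(L)$. We have $L'\le f(L)^2L/4$, and $L$ can only jump downwards. So $L$ is bounded above, and it needs a definite time to grow from any level $l>0$ to $2l$. Since $f(L)$ is unbounded, $\liminf L=0$, and therefore $L\to0$. The area then tends to zero as well.
\end{proof}

Some rule at contacts is necessary for uniqueness, as the examples of \cite{BP} show.

\subsection{The area-preserving flow}

For $\lambda=2\pi\chi/L$, each reconnection changes the forcing. We reconnect only as long as the forcing still presses the sheets together. Suppose that $\chi>0$ just before a singular time, so that all thin phases belong to the complement. Discard the vanished and collapsed curves, and let $\chi$ now denote the total rotation number of the remaining ones. A reconnection creates two cusps, each of turning $-\pi$, and so it lowers $\chi$ by one. The rule is:
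\begin{quote}
(R) Reconnect contacts one at a time while $\chi>0$, and keep the others.
\end{quote}
If $\chi<0$ before the singular time, all signs are reversed. If $\chi=0$, there are no contacts by Theorem \ref{structure}.

\begin{theorem}\label{apcsf}
The AP-CSF has a piecewise smooth solution on $[0,\infty)$ that starts from $E_0$ and obeys (R). It is unique up to the order in which simultaneous contacts are treated. For every such solution:
\begin{enumerate}
\item[(1)] the area is constant, and the larger of the numbers of components and holes is nonincreasing along regular times;
\item[(2)] there are finitely many singular times in $[0,\infty)$;
\item[(3)] the boundary curves converge smoothly and exponentially to circles of equal radius, which bound discs with disjoint interiors.
\end{enumerate}
\end{theorem}

\begin{proof}
We argue as for Theorem \ref{global}, and restart with $f(L)=2\pi\chi/L$ for the value of $\chi$ obtained from (R). At a kept contact, the new forcing vanishes or pushes the sheets apart. Their difference is then a nonnegative supersolution, and it becomes positive at once. So the restarted curves are embedded. If nothing other than contacts occurs, at least one contact is reconnected, so Definition \ref{solution}(c) holds. The area is constant because $\int\kappa\dd s=2\pi\chi$.

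Let $n$ be the number of curves. Then $n+|\chi|$ is twice the larger of the numbers of components and holes, so discarding curves does not increase it. A reconnection under (R) changes $n$ by one and lowers $|\chi|$ by one. This proves (1). By the isoperimetric inequality, $\lambda$ is bounded uniformly in time. Hence the solution is global.

The length decreases to a limit $L_\infty$, with $L'=-\int(\kappa-\lambda)^2\dd s$. Applying \eqref{mono} over unit time intervals bounds the length ratios by one constant $D$ for all $t\ge1$. For $P=(p,t)$ with $t\ge2$ and $r\le1$,
\[
\cD(P,r)\le\frac2r\big(L(t-1)-L_\infty\big)+4D\Lambda^2r^2 .
\]
Fix a small $r$. For large $t$, Theorem \ref{epsreg} excludes singular points and bounds the curvature. This proves (2).

Now $\chi$ is eventually constant. It is not zero, since $\int\kappa^2\dd s\ge4\pi^2/L$. The vector $p+\cN/\lambda$ has arclength derivative $(1-\kappa/\lambda)\cT$. So on the $i$-th curve it stays within $\|\kappa-\lambda\|_{L^1}/|\lambda|$ of a point $p_i$. Since $\int_\Gamma(\kappa-\lambda)\dd s=0$, we obtain
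\[
\Big|L-\frac{4\pi\chi|E_0|}L\Big|=\Big|\sum_i\int_{\Gamma_i}(\kappa-\lambda)\,(p+\cN/\lambda-p_i)\cdot\cN\dd s\Big|\le C\|\kappa-\lambda\|_{L^2}^2=-CL' .
\]
This is a form of the quantitative Alexandrov inequality of \cite{JMPS}. It implies that $L_\infty^2=4\pi\chi|E_0|$, so $\chi>0$, and that $L-L_\infty$ decays exponentially. All derivatives of $\kappa$ are bounded. By interpolation, $\kappa-\lambda$ and its derivatives decay exponentially, and (3) follows.
\end{proof}

\subsection{The level set flow}

For continuous $\lambda(t)$, let $u$ be the viscosity solution of
\[
u_t=|\nabla u|\Big(\operatorname{div}\frac{\nabla u}{|\nabla u|}-\lambda\Big)
\]
whose initial value is the truncated signed distance to $\partial E_0$, negative in $E_0$. We use the standard facts \cite{Giga} that $u$ is continuous, that the evolution of the closed sets $\{u\le c\}$ preserves inclusion and can be restarted at any time, and that it agrees with smooth embedded solutions while they exist.

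\begin{corollary}\label{levelset}
Let $\lambda\ge0$ be continuous, and let $E(t)$ be the solution of Theorem \ref{global}. Then $\{u(\cdot,t)\le0\}=\overline{E(t)}$ at all regular times.
\end{corollary}

\begin{proof}
Suppose that this holds before $T_j$. By continuity and comparison with discs, $\{u(\cdot,T_j)\le0\}$ is the limit of $\overline{E(t)}$. Since $\lambda\ge0$, Theorem \ref{structure} shows that it consists of $\overline{E(T_j)}$ and finitely many isolated points. It is enclosed by the curves $\gamma_{\eps,1}$ of Section 5 together with small circles about these points. The circles disappear after an arbitrarily short time. The curves $\gamma_{\eps,1}(t)$ are embedded in the plane, because their pockets lie inside those of the solution. Comparison and $\eps\to0$ give $\{u(\cdot,t)\le0\}\subset\overline{E(t)}$ shortly after $T_j$.

Conversely, for each $c>0$ we have $\overline{E(t')}\subset\{u(\cdot,t')\le c\}$ when $t'>T_j$ is close to $T_j$. This inclusion persists up to the next singular time, and we let $c\to0$.
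\end{proof}

\section{Conclusions}

We proved that planar curvature flows with a bounded, spatially constant forcing undergo only finitely many topological changes in finite time, classified these changes, and showed that the flow restarts uniquely after reconnection. For flows including perimeter terms and for the AP-CSF, every smooth bounded set thus has a piecewise smooth evolution, for all time or until extinction. This provides an exact solution against which parametric schemes with reconnection can be measured.

Some questions are not settled here. We have not proved error estimates for the schemes of \cite{JSZ} across a singular time; the stability bound \eqref{stab}, which controls the manifold distance, may be useful for this. We have not identified the solutions of Theorem \ref{apcsf} with flat flows. Finally, when $f$ is unbounded at zero, our argument does not exclude singular times accumulating at the final extinction time.

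\end{document}
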